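# On the Space Complexity of Randomised Machines with a Stack

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study randomised Turing machines that run in polynomial time, have a work tape of logarithmic length, and may also use a stack of unlimited height. We show that every language accepted by such a machine with bounded error can be decided deterministically in space $O(\log^2 n/\log\log n)$. The previous bound was $O(\log^2 n)$. The derandomisation theorems that go below that bound, starting with the one of Saks and Zhou, apply only to machines without a stack.

More generally, we approximate the acceptance probability with additive error $2^{-k}$ in space $O(\log^2 n/\log\log n+\log n\log k)$. Thus, space $o(\log^2 n)$ also suffices when the gap between acceptance and rejection is as small as $2^{-n^{o(1)}}$.

## 1 Introduction

A basic question about a randomised algorithm is how much memory a deterministic algorithm needs for the same task. For the class BPL (logarithmic space, polynomial time, bounded error), an early answer was $O(\log^2 n)$, obtained by computing the acceptance probability exactly [4]. Saks and Zhou [19] lowered this to $O(\log^{3/2}n)$, Hoza [12] improved it further, and a recent preprint announces $\mathrm L=\mathrm{BPL}$ [16]. All these results use that the machine has polynomially many configurations. This fails once the machine is given a stack, that is, once it may make recursive calls.

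In this paper, we ask whether the bound $O(\log^2 n)$ can also be beaten in the presence of a stack, and we answer this positively. We write BPAuxPDA[poly, log] for the class of languages accepted with bounded error by randomised polynomial-time, logarithmic-space machines with a stack. We prove the following.

- BPAuxPDA[poly, log] is contained in $\mathrm{DSPACE}(\log^2 n/\log\log n)$ (Corollary 12).
- The acceptance probability of such a machine can be approximated with error $2^{-k}$ in space $O(\log^2 n/\log\log n+\log n\log k)$ (Theorem 13).
- The same space bound holds for non-deterministic machines with a stack that make at most $k$ choices (Corollary 14).

For polynomial $k$, the last two bounds become the classical $O(\log^2 n)$. They are $o(\log^2 n)$ whenever $k=n^{o(1)}$.

**Machines with a stack.** Deterministic and non-deterministic polynomial-time, logarithmic-space machines with a stack accept the classes LOGDCFL and LOGCFL [20]. Both are contained in $\mathrm{DSPACE}(\log^2 n)$ by the algorithm of Lewis, Stearns and Hartmanis [13]. Allender and Lange [1] saved a factor $\log\log n$ for reach-unambiguous logspace, which is a subclass of LOGDCFL [6]; see [3] for a recent extension.

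The randomised model contains both BPL and LOGDCFL. It was studied by Macarie and Ogihara [14] and by Venkateswaran [21]. Its acceptance probabilities are computed by arithmetic circuits of polynomial size and degree, which puts the class in $\mathrm{NC}^2$ and hence in space $O(\log^2 n)$. We are not aware of a better published space bound. Venkateswaran also stated an analogue of Nisan's theorem [15], with polynomial time and space $O(\log^2 n)$ simultaneously. Cheng and Wu [7] regard that statement as still open. Our result concerns space alone, and uses neither that statement nor [16].

**Ingredients of the proof.** As in Ruzzo's work [18], we use a table that describes runs from which a middle part has been cut out. We pass from the table for runs of length $K$ to the table for runs of length $\ell K$, where $\ell\approx\sqrt{\log n}$. There are $O(\log n/\log\log n)$ such levels, and we spend $O(\log n)$ bits on each.

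First, we show that a random run of length $\ell K$ can be simulated with $O(\ell)$ moves. The stack is divided into segments, and each segment is remembered by two configurations only. Cook [10] recomputes forgotten parts of a stack. This is not possible here, because the coins that produced them are gone. Instead, we treat the content of a segment as a fresh sample from its conditional distribution.

Second, conditioning multiplies errors by a polynomial on each level. We undo this with one step of Newton's method, using that the table itself approximates the inverse of the relevant Jacobian. Newton's method was applied to recursive probabilistic systems by Etessami and Yannakakis [11]. Boosting the precision between levels was used for machines without a stack in [8, 17].

Third, the levels must share both their random bits and their memory. For the random bits, we use the shifted rounding of Saks and Zhou [19], with a sampler as in Armoni [2]. For the memory, we adapt the procedure of Cook and Mertz [9], which builds on catalytic computation [5] and also underlies Williams' simulation of time by space [22].

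**Paper overview.** Section 2 contains the definitions and reduces our task to a problem on pushdown systems. The simulation with few moves is given in Section 3, the Newton step in Section 4, and the sharing of memory in Section 5. These are combined into the algorithm in Section 6. Section 7 treats small errors and limited non-determinism, and Section 8 lists open problems.

## 2 Definitions

All logarithms are binary. We use standard facts on space-bounded computation, such as composing algorithms by recomputing the bits of intermediate results.

### 2.1 Machines and Classes

A *randomised machine with a stack* has a read-only input tape, a work tape, and a stack of which only the top symbol is accessible. It can toss fair coins, and it cannot look at an old coin again unless it has stored it. Only the work tape counts towards its space, and its time bound must hold for all outcomes of the coins. It has *bounded error* if it gives the correct answer with probability at least $2/3$ on every input.

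### 2.2 From machines to pushdown systems

A *pushdown system* has a finite set $C$ of *configurations*, an integer $T\ge2$, and a *time* $\tau(c)\in\{0,\dots,T\}$ for each $c\in C$. Each configuration of time less than $T$ is either *pushing* or *popping*.

- A pushing configuration $a$ has two successors of time $\tau(a)+1$, which may be equal. In a step from $a$, the system puts $a$ itself on the stack and moves to a successor chosen by a fair coin. We write $p(a,a')$ for the probability of moving to $a'$.
- For each popping $g$ and pushing $a$, a configuration $\mathrm{pop}(a,g)$ of time $\tau(g)+1$ is given. In a step from $g$, the system removes the top symbol $a$ and moves to $\mathrm{pop}(a,g)$. If the stack is empty, the run ends in $g$, and we say that it *underflows*.

Stacks are written from bottom to top, and $\varepsilon$ is the empty stack. Let $R(c,\beta;d,\gamma)$ be the probability that the run starting in $c$ with stack $\beta$ is in $d$ with stack $\gamma$ at time $\tau(d)$. This is zero if $\tau(d)<\tau(c)$. We define
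$$\mu_{c,d}(\beta)=R(c,\varepsilon;d,\beta),\qquad I(c,d)=\mu_{c,d}(\varepsilon),\qquad U(c,d)=\sum_\beta\mu_{c,d}(\beta),$$
$$G(c,d;e,f)=\sum_\beta \mu_{c,d}(\beta)\,R(e,\beta;f,\varepsilon).$$
In words, $G(c,d;e,f)$ is the probability that a run goes from $c$ to $d$, and that a second run, starting in $e$ with the stack left by the first, arrives in $f$ with an empty stack. All these numbers lie in $[0,1]$.

We also put $S(a,a';g,f)=p(a,a')$ if $a$ is pushing, $g$ is popping and $\mathrm{pop}(a,g)=f$. Otherwise, $S(a,a';g,f)=0$.

> **Pushdown Probability**
> **Input:** A pushdown system with $T$ in unary, and configurations $c_0,c_1$. Let $N$ be the input size.
> **Task:** Compute $I(c_0,c_1)$ with additive error at most $1/N$.

**Lemma 1.** *Let $s(n)\ge\log n$ be space constructible, and let $M$ be a randomised machine with a stack that uses space $O(s)$ and time $2^{O(s)}$. For each input $x$, there is an instance of Pushdown Probability of size $2^{O(s)}$ in which $I(c_0,c_1)$ is the probability that $M$ accepts $x$. Each bit of this instance can be computed in space $O(s)$.*

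*Proof.* We first modify $M$. It reads the stack only by popping, and a bottom marker prevents underflow. A step that does not touch the stack is replaced by pushing and popping a dummy symbol. Coins are tossed only in pushing steps, and do not influence the symbol pushed in that step.

When $M$ is done, it empties the stack, resets its tape and heads, and remembers only its answer. It then pushes and pops a dummy symbol until a fixed even time $T=2^{O(s)}$. The stack height has the parity of the time, so the stack is empty at time $T$.

Let a configuration consist of the time, the state, the work tape and the head positions. A pushing configuration determines the symbol that it pushes, so we can push the configuration instead. Transitions that are never used are defined arbitrarily. Take the initial configuration as $c_0$, and the accepting configuration of time $T$ as $c_1$. ∎

We add to the system new configurations $\varphi_0,\dots,\varphi_T$ with $\tau(\varphi_t)=t$. For $t<T$, we let $\varphi_t$ be popping, with $\mathrm{pop}(a,\varphi_t)=\varphi_{t+1}$ for all $a$. This does not affect runs from the old configurations. By increasing $N$, we assume that $|C|\le N$, that $T<N$, and that $N$ exceeds a suitable constant.

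A quadruple $(c,d;e,f)$ is *$K$-short* if $0\le\tau(d)-\tau(c)\le K$ and $0\le\tau(f)-\tau(e)\le K$. A *$K$-table* assigns a number to each $K$-short quadruple. Its *error* is the largest absolute difference between one of its entries and the corresponding value of $G$.

**Observation 2.** *We have $I(c,d)=G(c,d;d,d)$. If $0\le\tau(d)-\tau(c)\le K\le T$, then $U(c,d)=\sum_{t=0}^{K}G(c,d;\varphi_0,\varphi_t)$.*

The second identity holds because $R(\varphi_0,\beta;\varphi_t,\varepsilon)$ is $1$ if $|\beta|=t$, and $0$ otherwise.

## 3 Simulating a run with few moves

In this section, we show how to estimate an entry of the $\ell K$-table from a $K$-table. Fix $1\le K\le T$, an integer $\ell\ge2$ with $q:=4\ell+2\le N$, and an $\ell K$-short quadruple $(c^*,d^*;e^*,f^*)$. Consider the following experiment.

1. Run the system from $c^*$ with an empty stack until time $\tau(d^*)$. Reject unless it arrives in $d^*$.
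2. Keep the stack, change the configuration to $e^*$, and run until time $\tau(f^*)$. Reject unless it arrives in $f^*$.
3. Keep the stack, change the configuration to $\varphi_0$, and run until time $1$. Accept if and only if the run underflows before time $1$.

The third phase tests whether the stack is empty, so the experiment accepts with probability $G(c^*,d^*;e^*,f^*)$. We cut each of the first two phases into at most $\ell$ *epochs* of at most $K$ steps. The third phase is a single epoch.

### 3.1 Segments and moves

We keep the stack divided into *segments*, which may be empty. Each segment has a pair of configurations as its *label*. At the start, there is one empty segment, with label $(c^*,c^*)$.

The experiment proceeds in *moves*. Let $e$ be the current configuration, and let $t$ be the time at which the current epoch ends. Let the top segment have label $(c,d)$ and content $\beta$. We call $(c,d,e,t)$ the *request* of the move. We ignore the lower segments, and follow the run from $e$ with stack $\beta$ until time $t$, unless it underflows earlier. There are two kinds of *outcome*.

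- **Exit $g$.** The run underflows in $g$, with $\tau(g)<t$. We delete the top segment, which is now empty, and continue the epoch from $g$. If no segment is left, the whole stack has underflowed, and the experiment ends.
- **Stay $(a,g,f)$.** The run arrives in $f$ at time $t$. Its stack is $\beta'\gamma$, where $\beta'$ is the part of $\beta$ that was never popped. If $\beta'\ne\beta$, then $a$ is the lowest symbol of $\beta$ that was popped, and $g$ is the configuration right after that pop. If $\beta'=\beta$, then $(a,g)=(d,e)$. We replace the top segment by a segment $\beta'$ with label $(c,a)$, followed by a segment $\gamma$ with label $(g,f)$. The epoch ends.

The *admissible* outcomes of a request are the exits with $g$ popping and $\tau(e)\le\tau(g)<t$, and the stays with $\tau(c)\le\tau(a)\le\tau(d)$ and $\tau(e)\le\tau(g)\le\tau(f)=t$. There are at most $2N^3$ of these, and every outcome that occurs is admissible.

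As long as outcomes are admissible, every label $(c,d)$ satisfies $0\le\tau(d)-\tau(c)\le K$. There is at most one stay per epoch, and a stay in the third phase ends the experiment. So there are at most $2\ell+1$ stays and $2\ell+1$ exits, and hence at most $q$ moves. The outcomes determine the labels, the next request, and the result of the experiment.

We give the admissible outcomes the following *weights*:
$$\mathrm{wt}(\text{exit }g)=G(c,d;e,g),\qquad \mathrm{wt}(\text{stay }(a,g,f))=U(c,a)\,V(a,d;e,g)\,U(g,f),$$
where
$$V(a,d;e,g)=[a=d\text{ and }g=e]+\sum_{a',g'}S(a,a';g',g)\,G(a',d;e,g').$$

**Lemma 3.** *Condition on any sequence of outcomes that has positive probability. Then the contents of the segments are independent, and a segment with label $(c,d)$ has distribution $\mu_{c,d}/U(c,d)$. If there is a next move, and its request is $(c,d,e,t)$, then it has outcome $o$ with probability $\mathrm{wt}(o)/U(c,d)$.*

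*Proof.* We use induction on the number of moves. The first statement holds initially, since $\mu_{c^*,c^*}$ is concentrated on $\varepsilon$. A change of phase does not touch the stack. A move depends only on the top segment and on fresh coins. Hence the lower segments keep their distributions, and they remain independent of everything that happens in the move.

The probability of exit $g$ is
$$\sum_\beta\frac{\mu_{c,d}(\beta)}{U(c,d)}\,R(e,\beta;g,\varepsilon)=\frac{G(c,d;e,g)}{U(c,d)}.$$

We claim that the probability of stay $(a,g,f)$, together with given new contents $\beta'$ and $\gamma$, is
$$\frac{\mu_{c,a}(\beta')\;V(a,d;e,g)\;\mu_{g,f}(\gamma)}{U(c,d)}.\tag{1}$$
If no symbol of the top segment is popped, then $(a,g)=(d,e)$ and the probability is $\mu_{c,d}(\beta')\mu_{e,f}(\gamma)/U(c,d)$. This accounts for the first term of $V$.

Otherwise, the old content has the form $\beta'a\beta''$. In a run from $c$ that builds this stack, the symbol $a$ is pushed from configuration $a$ at time $\tau(a)$, and is not popped afterwards. Therefore
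$$\mu_{c,d}(\beta'a\beta'')=\mu_{c,a}(\beta')\sum_{a'}p(a,a')\,\mu_{a',d}(\beta'').$$
The run from $e$ must remove $\beta''$, pop $a$ while moving to $g$, and then build $\gamma$ without touching $\beta'$. This has probability
$$\sum_{g':\,\mathrm{pop}(a,g')=g}R(e,\beta'';g',\varepsilon)\,\mu_{g,f}(\gamma).$$
Multiplying the two expressions and summing over $\beta''$ gives the second term of $V$. This proves (1).

Summing (1) over $\beta'$ and $\gamma$ gives the stated probability of the outcome. Since (1) is a product of a function of $\beta'$ and a function of $\gamma$, the two new segments are independent and have the stated distributions. ∎

The denominator $U(c,d)$ can be exponentially small. The next lemma shows that such labels are correspondingly rare.

**Lemma 4.** *The probability that some request of the experiment has top label $(c,d)$ is at most $2U(c,d)$.*

*Proof.* This is clear for the label $(c^*,c^*)$, as $U(c^*,c^*)=1$. Any other such label is created in the first or second phase.

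When a segment gets the label $(g,f)$, the run has just gone from $g$ to $f$ without popping a symbol that was on the stack at time $\tau(g)$. Later labels of this segment have the form $(g,a)$, where $a$ is a configuration on that same stretch of the run.

So if $(c,d)$ occurs, then in one of the first two phases the run is in $c$ at time $\tau(c)$, and goes on to $d$ without popping a symbol that was present at time $\tau(c)$. For a fixed phase, this has probability at most $U(c,d)$. ∎

### 3.2 Using an approximate table

By Lemma 3, we can carry out the experiment while storing only the labels. By Observation 2, the weights involve only values of $G$ on $K$-short quadruples, and values that vanish because their times are in the wrong order.

Let $\tilde G$ be a $K$-table with entries in $[0,1]$. Let $\widetilde{\mathrm{wt}}$ be the non-negative weights obtained by using $\tilde G$ in place of $G$. Fix a positive integer $P$ and an order on the outcomes.

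The procedure **Sample** receives a request and a number $r\in\{0,\dots,P-1\}$. It returns the first admissible outcome at which the partial sum of $\widetilde{\mathrm{wt}}$ exceeds $r/P$ times the total. It returns "failure" if the total is zero or the request is malformed.

The *simulation* with numbers $r_1,\dots,r_q$ performs the experiment on labels only, and obtains the outcome of move $m$ from Sample with $r_m$. It rejects on failure.

**Lemma 5.** *There is a constant $b_1$ such that the following holds. If $\tilde G$ has error at most $\delta$ and $P\ge1/\delta$, then the simulation with independent uniform $r_1,\dots,r_q$ accepts with probability within $N^{b_1}\delta$ of $G(c^*,d^*;e^*,f^*)$.*

*Proof.* Each weight is a sum of $N^{O(1)}$ products of at most three table entries, with coefficients in $[0,1]$. Thus, for each request,
$$\sum_o|\widetilde{\mathrm{wt}}(o)-\mathrm{wt}(o)|\le N^{b_0}\delta$$
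for a constant $b_0$.

Consider a request $(c,d,e,t)$ that has positive probability in the experiment. By Lemma 3, its true weights sum to $U(c,d)$. After normalising, the two weight functions therefore have total variation distance at most $N^{b_0}\delta/U(c,d)$. If the approximate total is zero, this bound is at least $1$, so it covers failure too. Using the discrete number $r$ changes the probability of each outcome by at most $1/P$, which adds at most $N^3/P$ to the distance.

Couple the simulation with the experiment move by move, for as long as their outcomes agree. By Lemma 4, the probability that they first differ in a given move is at most
$$\frac{N^3}{P}+\sum_{(c,d):\,U(c,d)>0}2U(c,d)\cdot\frac{N^{b_0}\delta}{U(c,d)}\;\le\; N^3\delta+2N^{b_0+2}\delta.$$
There are at most $q\le N$ moves, and the lemma follows. ∎

## 4 Restoring the precision

Lemma 5 loses a polynomial factor in precision, which we cannot afford on every level. We now show how to regain it.

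A function $X$ on quadruples acts as a linear map on $C\times C$ matrices, by
$$X[Y](c,f)=\sum_{d,e}X(c,d;e,f)\,Y(d,e).$$
Products of such functions denote composition of maps. We write $\mathbf 1$ for the identity matrix, and define
$$A=\mathbf 1-S[I],\qquad H[Y]=AYA-S[Y].$$

**Lemma 6.** *The matrix $A$ is the inverse of $I$, and the map $H$ is the inverse of $G$.*

*Proof.* Let $W=S[I]$. Then $W(a,f)$ is the probability that the run from $a$ with an empty stack first returns to an empty stack in $f$. The matrix $W$ is nilpotent, because it increases the time. Cutting a run at the moments when its stack is empty gives $I=\sum_{h\ge0}W^h=A^{-1}$.

Let $D[Y]=IYI$. Consider the terms with $|\beta|=h$ in the definition of $G$. Cut the first run at the $h$ steps that push the symbols of $\beta$, and cut the second run at the $h$ steps that pop them. Each remaining piece starts and ends at the same height and never goes below it, so it contributes an entry of $I$. Each push, with its matching pop, contributes an entry of $S$.

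These terms therefore sum to $D(SD)^h$. The map $SD$ is nilpotent, again because it increases the time. Hence $G=D(\mathrm{id}-SD)^{-1}$, and its inverse is $D^{-1}-S=H$. ∎

**Lemma 7.** *There are a constant $b_2$ and a map* **Refine** *from $K$-tables to $K$-tables such that, if $\hat G$ has error at most $\delta\le1$, then $\mathrm{Refine}(\hat G)$ has error at most $N^{b_2}\delta^2$. Each entry of $\mathrm{Refine}(\hat G)$ is given by a fixed formula in the entries of $\hat G$ and $S$, built from a constant number of additions, subtractions, products and sums over $C$.*

*Proof.* For the analysis, extend $\hat G$ to all quadruples by the true values of $G$. Define
$$\hat I(c,d)=\hat G(c,d;d,d),\qquad \hat A=\mathbf 1-S[\hat I],\qquad I'=\hat I+\hat G\big[(\mathbf 1-\hat A\hat I)\hat A\big],$$
$$A'=\mathbf 1-S[I'],\qquad H'[Y]=A'YA'-S[Y],\qquad G'=2\hat G-\hat GH'\hat G.$$
Let $\mathrm{Refine}(\hat G)$ be the restriction of $G'$ to the $K$-short quadruples.

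We first check that this does not use the added values. Every matrix above vanishes at $(c,d)$ if $\tau(d)<\tau(c)$. Every function on quadruples above vanishes at $(c,d;e,f)$ if $\tau(d)<\tau(c)$ or $\tau(f)<\tau(e)$. Consequently, an entry $I'(x,y)$ depends only on entries of $\hat G$ whose four times lie between $\tau(x)$ and $\tau(y)$.

Next, $(\hat GH'\hat G)(c,d;e,f)$ is a sum of terms
$$\hat G(c,x;y,f)\,H'(x,x';y',y)\,\hat G(x',d;e,y')$$
with $\tau(c)\le\tau(x)\le\tau(x')\le\tau(d)$ and $\tau(e)\le\tau(y')\le\tau(y)\le\tau(f)$. The middle factor equals $A'(x,x')A'(y',y)-S(x,x';y',y)$. So a $K$-short entry of $G'$ depends only on $K$-short entries of $\hat G$.

We now bound the error. Write $X\approx X'$ if all entries of $X-X'$ have absolute value at most $N^{O(1)}\delta^2$. The entries of $\Delta=\hat I-I$ and of $\Gamma=\hat G-G$ are at most $\delta$ in absolute value, and all other entries that occur are bounded by $N^{O(1)}$. Using $\hat A=A-S[\Delta]$ and $AI=\mathbf 1$, we get
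$$\mathbf 1-\hat A\hat I=-A\Delta+S[\Delta]\,I+S[\Delta]\,\Delta.$$
Multiplying on the right by $\hat A$, and using $IA=\mathbf 1$, gives
$$(\mathbf 1-\hat A\hat I)\hat A\approx-A\Delta A+S[\Delta]=-H[\Delta].$$
By Lemma 6, $I'\approx\hat I-GH[\Delta]=I$. It follows that $A'\approx A$ and $H'\approx H$. Finally, again by Lemma 6,
$$G'\approx2\hat G-\hat GH\hat G=G-\Gamma H\Gamma\approx G.$$
This completes the proof. ∎

## 5 Sharing memory between the levels

The simulation of Section 3 stores $O(\ell)$ labels. Storing these separately on each level would take too much space. We therefore let all levels use the same registers, without erasing their contents.

Fix integers $q$ and $w$, and a prime $\rho$ with $qw+2\le\rho\le2(qw+2)$. We set aside *registers* $Z_1,\dots,Z_q$, each holding a vector in $\mathbb F_\rho^w$, and a *scratch area* of $O(qw)$ bits.

A procedure is *tidy* if, for every initial content of the registers, it returns the correct value and leaves the registers as it found them. It may overwrite the scratch area. Its *cost* is the number of bits that it uses, including in its subroutines, outside the registers and the scratch area.

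The next lemma is the procedure of Cook and Mertz [9], arranged for a sequence of adaptive queries.

**Lemma 8.** *Let $\Phi\colon\{0,1\}^w\to\{0,1\}^w$ have a tidy procedure of cost $m$. Let $u_i\colon\{0,1\}^{(i-1)w}\to\{0,1\}^w$ for $1\le i\le q$, and let $\mathrm{out}\colon\{0,1\}^{qw}\to\{0,1\}$. Suppose that the functions $u_i$ and $\mathrm{out}$ can be evaluated in space $O(qw)$, given read access to the input and to data already in memory. Define*
$$y_i=\Phi(u_i(y_1,\dots,y_{i-1}))\quad(1\le i\le q),\qquad y_{q+1}=\mathrm{out}(y_1,\dots,y_q).$$
*Then $y_{q+1}$ has a tidy procedure of cost $m+O(w+q\log(qw))$.*

*Proof.* For a Boolean string $z$, let $\chi_z(X)=\prod_h\big(z_hX_h+(1-z_h)(1-X_h)\big)$. Over $\mathbb F_\rho$, define
$$\psi_{i,u}=\sum_{z:\,u_i(z)=u}\chi_z,\qquad F_i=\sum_{u\in\{0,1\}^w}\Phi(u)\,\psi_{i,u}\quad(i\le q),\qquad F_{q+1}=\sum_z\mathrm{out}(z)\,\chi_z.$$
Each coordinate of $F_i$ is a polynomial of degree at most $qw<\rho-1$, and $F_i(y_1,\dots,y_{i-1})=y_i$. We allocate one extra register $Z_{q+1}\in\mathbb F_\rho$, set it to zero, and count it towards the cost.

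For $\sigma\in\{1,-1\}$, we define a routine $\mathrm{Add}(i,\sigma)$ that adds $\sigma y_i$ to $Z_i$ and restores all other registers. It does the following for each non-zero $\lambda\in\mathbb F_\rho$.

1. Multiply $Z_1,\dots,Z_{i-1}$ by $\lambda$.
2. Call $\mathrm{Add}(j,1)$ for each $j<i$.
3. Subtract $\sigma F_i(Z_1,\dots,Z_{i-1})$ from $Z_i$.
4. Call $\mathrm{Add}(j,-1)$ for each $j<i$.
5. Divide $Z_1,\dots,Z_{i-1}$ by $\lambda$.

Let $\zeta$ be the initial content of $Z_1,\dots,Z_{i-1}$, and let $y=(y_1,\dots,y_{i-1})$. By induction on $i$, these registers hold $\lambda\zeta+y$ in step 3, and they hold $\zeta$ after step 5. Every polynomial $g$ of degree less than $\rho-1$ satisfies $\sum_{\lambda\ne0}g(\lambda)=-g(0)$. So the total change to $Z_i$ is
$$-\sigma\sum_{\lambda\ne0}F_i(\lambda\zeta+y)=\sigma F_i(y)=\sigma y_i.$$

To carry out step 3 for $i\le q$, we loop over $u\in\{0,1\}^w$. For each $u$, we first call the procedure for $\Phi(u)$, which restores the registers. We then compute $\psi_{i,u}(Z_1,\dots,Z_{i-1})$ by enumerating $z$ in the scratch area, and subtract $\sigma\Phi(u)\psi_{i,u}$ from $Z_i$. Nothing in the scratch area has to survive a call to $\Phi$. For $i=q+1$, step 3 needs no such calls.

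The recursion of Add has depth at most $q+1$, and each call stores $O(\log(qw))$ bits. Only the deepest call can be in step 3, where it uses $m+O(w+\log\rho)$ further bits. Running $\mathrm{Add}(q+1,1)$ leaves $y_{q+1}$ in $Z_{q+1}$. ∎

## 6 An algorithm for Pushdown Probability

We now combine the three ingredients. Let $b\ge6$ be an integer with $b\ge b_1$ and $b\ge b_2$. We use the following parameters.

- $\ell=\lceil\sqrt{\log N}\,\rceil$ and $q=4\ell+2$.
- $L$ is the least integer with $\ell^L\ge T$, so $L=O(\log N/\log\log N)$.
- $\delta$ is the largest power of two that is at most $N^{-4b}$.
- $P$ is the least prime that is at least $N^6/\delta^2$.

The algorithm depends on two random choices, which we later remove by enumeration. The *shift* $\theta$ is one of the $N^5$ numbers $h\delta/N^5$ with $0\le h<N^5$. The *seed* is a vector $\omega=(\alpha_1,\alpha_1',\dots,\alpha_q,\alpha_q')\in\mathbb F_P^{2q}$. The same shift and seed are used on every level. Let $\mathrm{round}_\theta(v)$ be $\delta\lfloor(v+\theta)/\delta\rfloor$, clipped to $[0,1]$.

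We define an $\ell^j$-table $G_j$ for each $0\le j\le L$. The table $G_0$ is obtained by applying $\mathrm{round}_\theta$ to the true values of $G$. These can be computed directly, since both runs have at most one step. For $j\ge1$, we take three steps.

1. **Estimate.** For an $\ell^j$-short quadruple $x$, consider the simulation for $x$ with $K=\ell^{j-1}$ and table $G_{j-1}$. Let $E_j(x)$ be the fraction of $i\in\mathbb F_P$ for which it accepts with the numbers $r_m=\alpha_mi+\alpha_m'\bmod P$.
2. **Refine.** Compute $\mathrm{Refine}(E_j)$.
3. **Round.** Apply $\mathrm{round}_\theta$ to each entry. The result is $G_j$.

**Claim 9.** *For at least a fraction $1-2/N$ of the pairs $(\theta,\omega)$, the table $G_L$ has error at most $\delta$.*

*Proof.* Let $\xi=\delta/(3N^5)$. Call $\theta$ *safe* if, for every quadruple $x$, the number $G(x)+\theta$ has distance more than $\xi$ from $\delta\mathbb Z$. Distinct shifts are more than $2\xi$ apart modulo $\delta$. So each quadruple makes at most one shift unsafe, and at most a fraction $1/N$ of the shifts is unsafe.

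Fix a safe $\theta$. Let $\bar G_j$ be the $\ell^j$-table obtained by applying $\mathrm{round}_\theta$ to the true values of $G$. It has error at most $\delta$, and it does not depend on $\omega$.

For $1\le j\le L$, let $\bar E_j$ be defined like $E_j$, but with the table $\bar G_{j-1}$. When $\omega$ is uniform, the $P$ vectors $(\alpha_mi+\alpha_m')_{m\le q}$ are uniform in $\mathbb F_P^q$ and pairwise independent. By Lemma 5, the expectation of $\bar E_j(x)$ is within $N^b\delta$ of $G(x)$. By Chebyshev's inequality, $\bar E_j(x)$ deviates from its expectation by more than $\delta$ with probability at most $1/(P\delta^2)\le N^{-6}$.

There are at most $N^5$ pairs $(j,x)$. Hence, for at least a fraction $1-1/N$ of the seeds, all the tables $\bar E_j$ have error at most $2N^b\delta$.

For such a seed, we show by induction that $G_j=\bar G_j$. This holds for $j=0$. If $G_{j-1}=\bar G_{j-1}$, then $E_j=\bar E_j$. By Lemma 7, the error of $\mathrm{Refine}(E_j)$ is at most
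$$N^b(2N^b\delta)^2\le4N^{-b}\delta\le\xi.$$
Since $\theta$ is safe, rounding this table gives the same result as rounding the true values. So $G_j=\bar G_j$. ∎

We use Lemma 8 with a word length $w=O(\log N)$ that is large enough to encode a request with a number $r$, and to encode an outcome.

**Claim 10.** *For all $\theta$ and $\omega$, an entry of $G_j$ has a tidy procedure of cost $O((j+1)\log N)$.*

*Proof.* This is clear for $j=0$. Suppose that the entries of $G_{j-1}$ have a tidy procedure of cost $m$.

These entries are multiples of $\delta$ in $[0,1]$. Hence Sample can compute its weights and partial sums exactly, with a constant number of loops and with numbers of $O(\log N)$ bits. It requests table entries whenever it needs them. So Sample has a tidy procedure of cost $m+O(\log N)$.

Fix a quadruple $x$ and an index $i\in\mathbb F_P$, and keep them in memory. The simulation makes at most $q$ adaptive queries to Sample and returns one bit. Its next query, and its final answer, can be computed from the earlier outcomes in space $O(qw)$ by replaying the list of labels. We extend these functions to all Boolean strings: after an inadmissible answer the simulation rejects, and after it has ended it asks dummy queries.

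Lemma 8 now gives a tidy procedure for the result of the simulation. Its cost is $m+O(\log N)$, because $q\log(qw)=O(\sqrt{\log N}\log\log N)$.

Averaging over $i$ takes $O(\log N)$ further bits. The entries of $E_j$ are multiples of $1/P$ in $[0,1]$, so the formula of Lemma 7 can be evaluated exactly, and its value rounded, with another $O(\log N)$ bits. Thus each level adds $O(\log N)$ to the cost. ∎

The seed and the scratch area take $O(\log^{3/2}N)$ bits, and the registers take $O(\log^{3/2}N\log\log N)$ bits. These are allocated only once. By Claim 10, an entry of $G_L$ is therefore computed in total space $O(\log^2N/\log\log N)$.

Finally, we return the median of this entry over all pairs $(\theta,\omega)$. To find it, we go through the multiples $v$ of $\delta$ in $[0,1]$, and count the pairs that give a value of at most $v$. This takes $O(q\log N)$ further bits. By Claim 9, more than half of the values are within $\delta$ of the true value, and hence so is the median. With Observation 2, we obtain the following.

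**Theorem 11.** *A $T$-table of error at most $N^{-4b}$ can be computed deterministically in space $O(\log^2N/\log\log N)$. In particular, Pushdown Probability can be solved in this space.*

Lemma 1 now gives our main result.

**Corollary 12.** *BPAuxPDA[poly, log] $\subseteq\mathrm{DSPACE}(\log^2n/\log\log n)$. More generally, let $s(n)\ge\log n$ be space constructible. Every language accepted with bounded error by a randomised machine with a stack in space $O(s)$ and time $2^{O(s)}$ is in $\mathrm{DSPACE}(s^2/\log s)$.*

## 7 Smaller errors and limited non-determinism

The Newton step can also be applied after the last level. This gives much higher precision at little extra cost.

**Theorem 13.** *For $2\le k\le N$, the value $I(c_0,c_1)$ can be computed deterministically with additive error $2^{-k}$ in space $O(\log^2N/\log\log N+\log N\log k)$.*

*Proof.* Start with the table of Theorem 11, and apply Refine $h=\lceil\log k\rceil$ times with $K=T$. Let $\delta_i$ be the error after $i$ applications. Lemma 7 gives $N^b\delta_{i+1}\le(N^b\delta_i)^2$, and we have $N^b\delta_0\le1/2$. Hence $\delta_h\le2^{-2^h}\le2^{-k}$.

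All entries are dyadic rationals. One application multiplies their length by at most a constant, so the lengths remain $N^{O(1)}$. Multiplication and iterated addition of binary numbers can be done in logarithmic space. So each application is a logarithmic-space map between tables of size $N^{O(1)}$. Composing $h$ such maps with the algorithm of Theorem 11 adds $O(h\log N)$ space. ∎

**Corollary 14.** *Let $k=k(n)\ge2$ be polynomially bounded and computable in logarithmic space. Let $M$ be a polynomial-time, logarithmic-space machine with a stack. The language of $M$ is in $\mathrm{DSPACE}(\log^2n/\log\log n+\log n\log k)$ in each of the following cases:*

1. *$M$ is randomised, and is correct with probability at least $1/2+2^{-k}$ on every input;*
2. *$M$ is non-deterministic, and makes at most $k$ binary choices on every computation path.*

*Proof.* In the second case, replace the choices by coin tosses. The acceptance probability is then either $0$ or at least $2^{-k}$. In both cases, apply Lemma 1, increase $N$ to at least $k+2$, and use Theorem 13 with error $2^{-k-2}$. ∎

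In particular, the bound $O(\log^2n/\log\log n)$ still holds for $k=n^{O(1/\log\log n)}$.

## 8 Conclusions

We have shown that bounded-error machines with a stack can be derandomised in less than $\log^2n$ space. The saving is only a factor $\log\log n$, and the bottleneck is Lemma 8. That lemma spends at least one bit per query, which limits $\ell$ to $O(\log n)$ if a level is to cost $O(\log n)$ bits. It remains open whether space $O(\log^{2-\eta}n)$ suffices for some $\eta>0$.

Our algorithm is not time efficient: it enumerates all seeds, and makes polynomially many recursive calls on each level. It would be interesting to know whether space $o(\log^2n)$ can be achieved in polynomial time, and whether BPAuxPDA[poly, log] equals LOGDCFL.

Finally, Corollary 14 gives no improvement for polynomially many non-deterministic choices. An improvement there would also improve Savitch's theorem. A natural intermediate case is that of unambiguous context-free languages. Our sampling argument does not apply to them, since their unique accepting run may have exponentially small probability.
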